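\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\p}{\partial}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\mathbf e}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{On entropy production in continuous steady subsonic flows\\ for Euler and Euler--Poisson models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a steady subsonic flow can produce entropy without containing a shock, and we find the H\"older exponent at which this becomes possible. Consider the three dimensional steady full Euler or Euler--Poisson system in a flat nozzle with periodic cross section. For every $\alpha<1/3$, every $C^\alpha$ neighborhood of a one dimensional subsonic flow contains weak solutions whose entropy production is any prescribed function that is small in $C^2$. The threshold is sharp, since no entropy is produced when $\alpha>1/3$. Our solutions can be changed inside any ball, in uncountably many ways, without changing the entropy production. Hence the subsonic nozzle problem can have uncountably many entropy solutions for boundary data arbitrarily close to the background in $C^\alpha$. The proof is a Newton--Nash iteration in which entropy waves and a constant anisotropic Reynolds stress maintain the entropy balance pointwise.
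\end{abstract}

\noindent Mathematics Subject Classification: 35Q31; 35Q35; 35D30; 76G25.

\noindent Key words: Euler--Poisson system, subsonic flow, entropy solution, Onsager exponent, convex integration.

\section{Introduction}

The steady motion of a polytropic gas of charged particles is governed by
\begin{equation}\label{EP}
\left\{\begin{array}{l}
\dv(\rho u)=0,\\
\dv(\rho u\otimes u)+\nabla p=\kappa\rho\nabla\varphi,\\
\dv(\rho uB)=0,\\
\Delta\varphi=\rho-b.
\end{array}\right.
\end{equation}
Here $\rho,u,p,\varphi$ are the density, velocity, pressure and electrostatic potential, and $b>0$ is a constant background charge. The temperature, the Bernoulli function and the specific entropy are
\[
T=\frac p\rho,\qquad B=\frac12|u|^2+c_pT-\kappa\varphi,\qquad s=c_p\ln T-\ln p,
\]
where $c_p=\gamma/(\gamma-1)$ and $\gamma>1$. For $\kappa=1$ this is the full Euler--Poisson system. For $\kappa=0$ the last equation decouples and the others are the full Euler system. The entropy production of a weak solution is the distribution $\dv(\rho us)$. An entropy solution is a weak solution for which it is nonnegative.

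Weng \cite{W14} proved that one dimensional subsonic flows of the isentropic Euler--Poisson system, with low Mach number and small electric field, are structurally stable in $[0,1]\times\mathbb T^2$. Small smooth changes of the incoming flow and of the exit pressure determine a unique nearby flow. This theory and its extensions to \eqref{EP} rest on the transport of $B$ and $s$ along streamlines. In the classical picture, $s$ changes along a streamline only at a shock, and a steady shock needs supersonic flow on one side. One therefore expects a subsonic flow to be free of losses and to be determined by its boundary data. We prove that in three dimensions both expectations fail for H\"older continuous entropy solutions, up to the exponent $1/3$ above which losses are impossible.

The study of subsonic Euler--Poisson flows goes back to Degond and Markowich \cite{DM}. Bae, Duan and Xie proved structural stability without smallness of the background for potential flows \cite{BDX16} and for the two dimensional full system \cite{BDX14}. They recently obtained global uniqueness results \cite{BDX26}. For three dimensional flows with vorticity see \cite{BW,W19}. One dimensional flows, including transonic shocks, were classified by Luo and Xin \cite{LX}. Weak entropy solutions without shocks arise in this subject as subsonic-sonic limits \cite{CHW}.

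The exponent $1/3$ is Onsager's. Constantin, E and Titi \cite{CET} proved energy conservation above it for incompressible flows. Their argument applies to gas dynamics \cite{DE,GMS}. Below $1/3$, the method of De Lellis and Sz\'ekelyhidi \cite{DS} led to nonconservative time dependent flows in three dimensions \cite{Is,BDSV} and in two dimensions \cite{GR,DLY}. See \cite{GS,MQ} for Onsager-type theorems in magnetohydrodynamics and barotropic gas dynamics. A pointwise energy or entropy inequality is harder to obtain. For time dependent flows it was reached with H\"older exponents below $1/7$ in \cite{DK,GK}, and in $L^3$-based spaces below $1/3$ in \cite{GKN}.

Less is known about steady flows. Bounded weak solutions were constructed by Choffrut and Sz\'ekelyhidi \cite{CS} in the incompressible case and by Huang \cite{H} in the compressible case. The closest work is that of Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. They constructed steady incompressible flows of prescribed topology in $C^\alpha$ for some $\alpha>0$, with no energy inequality. The flows in Theorem \ref{main} are steady, satisfy a prescribed local entropy balance, and reach every exponent below $1/3$.

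Let us describe the proof. When $u_1>0$, the variable $x_1$ acts as a time, and the fast oscillations must be nearly constant along streamlines. Shear waves of different directions then intersect, as they do in two dimensional unsteady flow. Following Giri and Radu \cite{GR}, we separate them by oscillating cutoffs and compensate with a Newton correction. Our cutoffs travel across the stream, an idea also used in \cite{DLY}.

The main difficulty is the entropy balance. Switching the shear waves on and off creates an error which is too large for later waves to remove. We remove it within the same step, by the following three devices.
\begin{itemize}
\item The error is absorbed into the variance of an entropy wave of higher frequency. Entropy waves of different directions can be superposed, so this variance can be kept positive everywhere.
\item A constant anisotropic stress is left for the next step. Its work on a small streamwise velocity perturbation cancels the error of the entropy wave itself.
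\item The work of the same stress on the shear waves gives an adjustable entropy flux across the stream.
\end{itemize}
The free functions are fixed by finitely many Picard iterations, in the spirit of K\"all\'en \cite{K}. The divergence is inverted by repeated integration by parts, as in \cite{BMNV}. Gevrey bounds on all spatial and streamwise derivatives make it unnecessary to mollify the flow, and the whole construction is local.

Section 2 sets up a relaxed system, the background flows and the notation for estimates. Section 3 states and proves the results. Some elementary calculations are left to the appendix.

\section{Preliminary}

\subsection{A relaxed formulation}

Put $m=\rho u$. We call $V=(m,\rho,p,\varphi,\nabla\varphi)$ a \emph{state} if $\rho,p,m_1>0$, $\dv m=0$ and $\Delta\varphi=\rho-b$. A \emph{flux} is a pair $R=(S,f)$ consisting of a symmetric matrix and a vector. Define
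\begin{gather*}
F(V)=\Big(m\otimes u+p\,\Id-\kappa\big(\nabla\varphi\otimes\nabla\varphi-\tfrac12|\nabla\varphi|^2\Id+b\varphi\,\Id\big),\ mB\Big),\\
Q(V)=-ms,\qquad z=T^{-1}(u,-1).
\end{gather*}
We write $z\cdot R=T^{-1}(Su-f)$ and $R:\nabla z=\dv(z\cdot R)-z\cdot\dv R$. Every smooth state satisfies
\begin{equation}\label{ident}
\dv F(V)=\big(m\cdot\nabla u+\nabla p-\kappa\rho\nabla\varphi,\ m\cdot\nabla B\big),\qquad \dv Q(V)=z\cdot\dv F(V).
\end{equation}
We will obtain a flow with entropy production $\sigma$ as a limit of smooth solutions of systems of the form
\begin{equation}\label{relax}
\dv\big(F(V)+R\big)=0,\qquad \dv\big(Q(V)+z\cdot R+em+J\big)=-\sigma,
\end{equation}
in which the flux $R$, the scalar $e$ and the vector $J$ tend to zero.

Given $V$, define the transverse part of a vector and an invertible linear map on fluxes by
\[
w^\perp=w-\frac{w_1}{m_1}\,m\in\{0\}\times\mathbb R^2,\qquad
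\mathcal C(S,f)=\Big(S,\ \frac{Su+\frac12(\operatorname{tr}S)u-f}{c_pT}\Big).
\]

\begin{lemma}\label{quad}
Let $\tilde V=V+\delta V$, $\dot u=(\delta m-u\,\delta\rho)/\rho$ and
\[
\mathcal H=\frac{|\tilde u-u|^2}{2T}+c_p\Big(\frac{\tilde T}T-1-\ln\frac{\tilde T}T\Big).
\]
Then, with $z=z(V)$,
\begin{align}
F(\tilde V)-F(V)&=\mathcal C^{-1}\big(\rho\,\dot u\otimes\dot u,\ \delta\rho\,\dot u\big)+\mathrm I+\mathrm{II}+\mathrm{III},\label{q1}\\
Q(\tilde V)-Q(V)-z\cdot\big(F(\tilde V)-F(V)\big)&=\tilde m\,\mathcal H+\mathrm I+\mathrm{II}.\label{q2}
\end{align}
Here $\mathrm I$ stands for terms linear in $\delta V$ with coefficients depending only on $V$. The terms $\mathrm{II}$ are quadratic in $\delta V$ and contain a factor $\delta p$, $\delta\varphi$ or $\nabla\delta\varphi$. The terms $\mathrm{III}$ are cubic. The coefficients of $\mathrm{II}$ and $\mathrm{III}$ are analytic in $(V,\tilde V)$.
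\end{lemma}

The calculation is given in the appendix.

\subsection{Background solutions}

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\Omega=[0,1]\times\mathbb T^2$. A \emph{background} is a smooth solution $(\rho_0,u_0\e_1,p_0,\varphi_0)(x_1)$ of \eqref{EP} on $\Omega$ with $\rho_0,p_0>0$ and $0<u_0<\sqrt{\gamma T_0}$. Its entropy and its mass flux $\rho_0u_0$ are constant, and
\[
(\gamma T_0-u_0^2)\rho_0'=\kappa\rho_0\varphi_0',\qquad\varphi_0''=\rho_0-b.
\]
Hence it is real analytic. We denote the corresponding state by $V_0$. The uniform subsonic flows with $\rho_0=b$, $\varphi_0=0$ are backgrounds. So are the polytropic flows considered in \cite{W14}. We do not assume that the Mach number or the electric field is small.

\subsection{Estimates for derivatives of all orders}

A \emph{frame} is a finite family of vector fields $Z_i$, which need not commute or be independent. Let $Z^I$ denote a product of $|I|$ of them. We write
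\[
f=O(M)\quad\text{if}\quad |Z^If|\le C^{|I|+1}(|I|!)^2M\ \text{ for all }I,\ |I|\ge0.
\]
The symbol $O$ always has this meaning in Section 3. A function is called Gevrey if it is $O(1)$ for the coordinate frame. Gevrey cutoff functions exist.

\begin{lemma}\label{calc}
The following statements hold pointwise, with new constants depending only on the old ones and on the number of fields and variables.
\begin{enumerate}
\item[(i)] If $f=O(M)$ and $g=O(M')$, then $fg=O(MM')$ and $Z_if=O(M)$.
\item[(ii)] If $f=O(M)$ and $c_{jk}=O(1)$, then $f=O(M)$ also for the frame $\sum_kc_{jk}Z_k$.
\item[(iii)] If $G(x,y)=O(M)$ for the frame $(Z_i,\p_y)$ and $Z_if=O(1)$ for all $i$, then $G(x,f(x))=O(M)$.
\end{enumerate}
\end{lemma}

The proof is in the appendix. By (iii), Taylor's formula for analytic functions holds with remainders in the sense of $O$, provided that the arguments stay in a compact subset of the domain of analyticity.

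\section{Entropy production near background solutions}

In the nozzle problem for \eqref{EP} one prescribes
\begin{equation}\label{bc}
\frac{u_2}{u_1},\ \frac{u_3}{u_1},\ B,\ s,\ \p_1\varphi\quad\text{on }x_1=0,\qquad\qquad p,\ \varphi\quad\text{on }x_1=1.
\end{equation}
These are the conditions of \cite{W14}, together with the incoming entropy.

\subsection{Main results}

\begin{theorem}\label{main}
Let $\kappa\in\{0,1\}$, and fix a background, $0<\alpha<1/3$ and $\delta>0$. There is $\epsilon_0>0$ such that the following holds for every $\sigma\in C^2(\Omega)$ with $\|\sigma\|_{C^2}\le\epsilon_0$.
\begin{enumerate}
\item[(i)] System \eqref{EP} has a weak solution $(\rho,u,p,\varphi)$ on $\Omega$ with $u_1>0$, $|u|^2<\gamma T$,
\[
\|(\rho,u,p)-(\rho_0,u_0\e_1,p_0)\|_{C^\alpha(\Omega)}+\|\varphi-\varphi_0\|_{C^{2,\alpha}(\Omega)}\le\delta,
\]
and
\[
\dv(\rho us)=\sigma\quad\text{in the sense of distributions.}
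\]
\item[(ii)] For every open ball $\mathcal B\subset\Omega$, there are uncountably many weak solutions which have the properties in {\rm(i)} and coincide with this solution outside $\mathcal B$.
\end{enumerate}
\end{theorem}

Taking for $\sigma$ a small positive constant, we obtain the following.

\begin{corollary}
For every $\alpha<1/3$ there are data \eqref{bc}, arbitrarily close in $C^\alpha$ to those of the background, for which \eqref{EP} has uncountably many uniformly subsonic entropy solutions in $C^\alpha(\Omega)$. All of them produce entropy at a positive rate throughout the nozzle.
\end{corollary}

The threshold cannot be raised, by the next proposition. It is a case of known results \cite{CET,DE,GMS}, and we recall its proof in the appendix.

\begin{proposition}\label{rigid}
If $\alpha>1/3$, every weak solution of \eqref{EP} with $\rho,u,p\in C^\alpha$, $\rho,p>0$ and $\varphi\in C^1$ satisfies $\dv(\rho us)=0$.
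\end{proposition}

\subsection{The iteration}

Consider the six pairs $(n,k)$ of orthogonal vectors
\[
(\e_2,\e_1),\ (\e_2,\e_3),\ (\e_2,\e_1+\e_3),\ (\e_3,\e_2),\ (\e_3,\e_1+\e_2),\ (\e_2+\e_3,\e_2-\e_3).
\]
The six matrices $k\otimes k$ are a basis of the symmetric matrices, and their sum is
\[
S_*=\begin{pmatrix}3&1&1\\1&3&-1\\1&-1&3\end{pmatrix}.
\]
We will use that
\begin{equation}\label{aniso}
\e_1\cdot S_*n\ge1\ \text{ for each of these }n,\qquad \e_2\cdot S_*\e_3\ne0.
\end{equation}
Attaching two signs $d,\varsigma\in\{\pm1\}$ to each pair gives 24 labels $(n_i,k_i,d_i,\varsigma_i)$.

Fix $0<\eta\le1/100$ with $\alpha(3+46\eta)<1-\eta$. For a small $a_0>0$ put
\[
a_{q+1}=a_q^{1+\eta},\qquad\Lambda_q=a_q^{-3-46\eta},\qquad\G_q=a_q^{-\eta^2},\qquad H_q=\G_q^8a_{q+1},\qquad\epsilon_0=a_0^4.
\]
Constants may depend on $\eta$, $\gamma$ and the background, but not on $q$ or $a_0$.

Extend $\sigma$ to $\mathbb R\times\mathbb T^2$ with comparable $C^2$ norm. Put $\sigma_0=0$. For $q\ge1$, let $\sigma_q$ be the mollification of $\sigma$ at scale $a_q^2$ with an even, compactly supported Gevrey kernel. The difference of two such kernels annihilates affine functions, and so do its derivatives. Together with $\|\sigma\|_{C^2}\le a_0^4$ for $q=0$, this gives
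\begin{equation}\label{sig}
|\p^\beta(\sigma_{q+1}-\sigma_q)|\le C^{|\beta|+1}(|\beta|!)^2a_q^4\,a_{q+1}^{-2|\beta|}\qquad(q\ge0).
\end{equation}

Given a state $V_q$, let $\|f\|_q=\sup_I\sup_\Omega|Z^If|/(|I|!)^2$ for the frame consisting of $\Lambda_q^{-1}\p_k$, $k=1,2,3$, and $(\Lambda_qa_q)^{-1}m_q\cdot\nabla$. We say that $(V_q,R_q,e_q,J_q)$, with $R_q=(S_q,f_q)$, is a \emph{stage $q$ solution} if it solves \eqref{relax} with $\sigma_q$ in place of $\sigma$ and
\begin{equation}\label{ind}
\begin{gathered}
\|V_q\|_q\le2+\sup|V_0|,\qquad\|\nabla V_q\|_q\le\Lambda_qa_q,\qquad\|J_q\|_q\le a_{q+1}^3,\\
\|S_q-a_{q+1}^2S_*\|_q+\|(f_q-S_qu_q)^\perp\|_q\le\G_q^{-1}a_{q+1}^2,\qquad
\|f_q\|_q+\|e_q-H_q^2\|_q\le\G_qa_{q+1}^2.
\end{gathered}
\end{equation}

\begin{proposition}\label{step}
There is $\delta_*\in(0,1/2)$, depending only on the background, such that the following holds when $a_0$ is small. For every stage $q$ solution with $|V_q-V_0|\le\delta_*$, there is a stage $q+1$ solution such that $U=(V_{q+1}-V_q,\nabla^2(\varphi_{q+1}-\varphi_q))$ satisfies
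\begin{equation}\label{incr}
|U|+\Lambda_{q+1}^{-1}|\nabla U|\le CH_q.
\end{equation}
The construction is local: if two stage $q$ solutions agree on an open set, so do their successors.
\end{proposition}

\subsection{Oscillating profiles}

Fix $q$ and drop it from the notation. Write $a=a_q$, $A=a_{q+1}$, $A_+=a_{q+2}$, $\lambda=\Lambda_q$, $\mu=\lambda a$ and $r=a/A$. Then
\begin{equation}\label{hier}
A_+=\frac A{\G r},\qquad H=\G^8A,\qquad\G^{100}\le r,\qquad r^{100}\le\frac1a.
\end{equation}
Fix an integer $N\ge20/\eta^2$, so that $\G^{-N}\le a^{20}$. The streamwise frequencies are
\[
\nu=\G^8\mu,\qquad\nu_1=\G\nu,\qquad\nu_2=\G^2\nu,\qquad\omega=\G^4\nu.
\]
The transverse frequencies $\lambda_1,\dots,\lambda_6$ are the integer parts of
\[
\G\lambda,\quad\G^2\lambda,\quad\G^{27}r^3\lambda,\quad\G^{35}r^3\lambda,\quad\G^{36}r^3\lambda,\quad\G^{37}r^3\lambda.
\]
Finally, put
\[
W=\frac{A^2\lambda}\nu=\frac A{\G^8r},\qquad P=\G^{-13}A_+^2=\G W^2,\qquad E=\nu H^2.
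\]
All comparisons of parameters below follow from these definitions and \eqref{hier}. The ones used most often are
\begin{equation}\label{rel}
\begin{gathered}
P\lambda_3\simeq\omega A,\qquad P\lambda_4\simeq\omega H,\qquad\lambda A=\mu/r,\qquad\G^2\omega H\le\mu,\\
H^2\le W,\qquad H^3\le W^2,\qquad1\le\mu\le\omega\le\lambda\le\lambda_6\le a^{-4}.
\end{gathered}
\end{equation}

We work with functions of $(x,\tau)\in\Omega\times\mathbb T^6$. Unless stated otherwise, $O$ refers to the frame
\begin{equation}\label{frame}
\lambda^{-1}\p_{x_k},\qquad\nu^{-1}m\cdot\nabla_x,\qquad\p_{\tau_1},\dots,\p_{\tau_6}.
\end{equation}
Thus $V=O(1)$ and $\nabla V=O(\mu)$. Let $\av f_l$ be the average of $f$ over $\tau_{l+1},\dots,\tau_6$, and put
\[
\av f=\av f_0,\qquad[f]_l=\av f_l-\av f_{l-1}.
\]
We call $f$ \emph{slow} if $f=\av f$, and \emph{of level $l$} if $f=[f]_l$. For $f$ of level $l$, let $\p_{\tau_l}^{-1}f$ be its primitive with zero mean. These operations commute with \eqref{frame}, so they preserve $O(M)$.

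\medskip\noindent\textbf{Cutoffs.}
All the following fixed functions are Gevrey and take values in $[0,1]$. Choose $\chi,\zeta^\sharp$ supported in $(-0.6,0.6)$, with $\sum_{j\in\mathbb Z}\chi^2(t-j)=1$ and $\zeta^\sharp=1$ near $[-0.5,0.5]$. Choose $\zeta$ supported in $(-0.7,0.7)$ and equal to one on $[-0.6,0.6]$. Put
\[
\chi_j=\chi(\nu x_1-j),\qquad\chi_{(l)}=\sum_{j\equiv l\ (\mathrm{mod}\ 2)}\chi_j\quad(l=1,2),
\]
and use the same notation for $\zeta$ and $\zeta^\sharp$.

Choose nonzero functions $\phi_{j,i},\phi^\sharp_{j,i}$ on $\mathbb T$, depending only on the label $i$ and the parity of $j$. We require that $\phi^\sharp_{j,i}=1$ near $\supp\phi_{j,i}$, and that the 48 functions $\phi^\sharp_{j,i}$ have disjoint supports. Define
\begin{gather*}
\pi_{j,i}=\prod_{l=1,2}\big(1-\zeta_{(l)}+\zeta_{(l)}\phi_{j,i}(\tau_l)\big),\qquad g_{j,i}=\chi_j\,\pi_{j,i}\,\av{\pi_{j,i}^2}^{-1/2},\\
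g^\sharp_{j,i}=\zeta_j\prod_{l=1,2}\big(1-\zeta^\sharp_{(l)}+\zeta^\sharp_{(l)}\phi^\sharp_{j,i}(\tau_l)\big).
\end{gather*}
Then $\av{g_{j,i}^2}=\chi_j^2$, and $g_{j,i}^\sharp=1$ near $\supp g_{j,i}$. The $g^\sharp_{j,i}$ have disjoint supports, because near each $x$ one of the two functions $\zeta^\sharp_{(l)}$ equals one. With $g^\sharp=\sum g^\sharp_{j,i}$, put
\[
\psi_4=\sin(\tfrac\pi2g^\sharp),\qquad\psi_{4+l}=\chi_{(l)}\cos(\tfrac\pi2g^\sharp)\quad(l=1,2).
\]
Then $\psi_4^2+\psi_5^2+\psi_6^2=1$. All these functions are $O(1)$. Let
\[
K_l=\supp\zeta_{(l)}\ \ (l=1,2),\qquad K_3=\bigcup\supp g_{j,i},\qquad K_l=\supp\psi_l\ \ (l=4,5,6).
\]
Note that $K_3$ does not meet $K_5\cup K_6$.

\medskip\noindent\textbf{Profiles.}
A \emph{profile} is a smooth function $f(x,\tau)$ such that $\p_{\tau_l}f=0$ outside $K_l$ for every $l$. Its part $[f]_l$ is a profile supported in $K_l$.

We will construct $\mathbb T$-valued phases $\theta_l$, each defined near $K_l$. The phases $\theta_1,\theta_2$ are slow, and the others are locally profiles depending only on $(x,\tau_1,\tau_2)$. From now on $\nabla$, $\dv$ and $\Delta$ are formed with the total derivatives
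\[
\p_k=\p_{x_k}+\sum_l(\p_k\theta_l)\,\p_{\tau_l}.
\]
These commute with each other and with the averages $\av\cdot_l$. They become ordinary derivatives after the substitution $\tau_l=\theta_l$, which we make only at the end. In particular, \eqref{ident} holds for profiles.

Our phases will satisfy $\nabla\theta_l=O(\lambda_l)$ and $|\nabla\theta_l|\ge\lambda_l/2$. Hence, if $f=\av f_l=O(M)$, then
\begin{equation}\label{grad}
\nabla f=\nabla\theta_l\,\p_{\tau_l}f+O(\lambda_lM/\G).
\end{equation}

\begin{lemma}\label{inv}
There are linear operators $\mathcal R$, acting on vectors and on symmetric matrices, and $\mathcal G$, acting on scalars, which are local in $x$, annihilate slow profiles and preserve levels. For $v=O(M)$ of level $l$ they satisfy:
\begin{enumerate}
\item[(i)] $\dv\mathcal Rv=\dv v$, and if $\dv v=O(\lambda_lM')$, then $\mathcal Rv=O(M'+a^{20}M)$;
\item[(ii)] $\mathcal Gv=O(M/\lambda_l^2)$ and $\Delta\mathcal Gv=v+O(a^{20}M)$.
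\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=\nabla\theta_l/|\nabla\theta_l|$ and $\Pi=\Id-n\otimes n$. Let $L$ be the matrix of $w\mapsto n\times w$, so that $LL^T=\Pi$. For a vector $v$ put
\[
v^\flat=\operatorname{curl}\big(|\nabla\theta_l|^{-1}L^T\p_{\tau_l}^{-1}v\big).
\]
For a symmetric matrix $v$ put, with summation over repeated indices,
\[
v^\flat_{ii'}=\varepsilon_{ijk}\varepsilon_{i'j'k'}\p_j\p_{j'}\Psi_{kk'},\qquad\Psi=|\nabla\theta_l|^{-2}L^T(\p_{\tau_l}^{-2}v)L.
\]
In both cases $v^\flat$ is divergence free, and in the second case it is symmetric. By \eqref{grad}, it equals $\Pi v$, respectively $\Pi v\Pi$, up to $O(M/\G)$. Also by \eqref{grad}, the contraction of $v$ with $n$ is $O(M'+M/\G)$. So $v-v^\flat=O(M'+M/\G)$, and it has the same divergence as $v$. Let $\mathcal R$ be the $N$-th iterate of $v\mapsto v-v^\flat$.

For (ii), we have $\Delta(|\nabla\theta_l|^{-2}\p_{\tau_l}^{-2}v)=v+O(M/\G)$. Repeat this $N$ times on the remainder and add the results.
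\end{proof}

For profiles $w,\tilde\rho,\tilde p$ with zero mean, define
\[
\mathcal P(w,\tilde\rho,\tilde p)=\big(w-\mathcal Rw,\ \Delta\mathcal G\tilde\rho,\ \tilde p,\ \mathcal G\tilde\rho,\ \nabla\mathcal G\tilde\rho\big).
\]
Adding this increment to a state preserves the mass equation and the Poisson equation exactly. In all three applications below, the increments of $p,\varphi,\nabla\varphi$ are $O(A^2)$.

\subsection{Proof of Proposition \ref{step}}

We add three increments, $V\to\hat V\to\check V\to V_+$. They depend on an unknown
\[
X=(y_1,\dots,y_5,\xi).
\]
Here $y_1$ is a slow symmetric matrix, $y_2,y_3$ are slow vectors in $\{0\}\times\mathbb R^2$, and $y_4,y_5$ are slow scalars. The last entry is a scalar profile $\xi=\xi_1+\dots+\xi_6$, with $\xi_l$ of level $l$. In Steps 1--6, $X$ is arbitrary subject to $X=O(1)$ and $|X|\le\delta_*$. It is chosen in Step 7.

\medskip\noindent\textbf{Step 1. Coordinates along streamlines and amplitudes.}
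Let $\mathbf D=m_1^{-1}m\cdot\nabla$ and $x'=(x_2,x_3)$. On $\Omega_j=\{x\in\Omega:|\nu x_1-j|<1\}$ define
\[
Y_j=\sum_{\ell=0}^N\frac{(j/\nu-x_1)^\ell}{\ell!}\,\mathbf D^\ell x',\qquad\Phi_j=(x_1,Y_j).
\]
We have $\p_k\mathbf Df=\mathbf D\p_kf+\p_k(m/m_1)\cdot\nabla f$. By induction, \eqref{ind} therefore gives $\mathbf D^\ell x'=O(\mu^{\ell-1})$ and $\nabla\mathbf D^\ell x'=O(\mu^\ell)$ for $1\le\ell\le N+1$. These bounds hold for the frame of $\|\cdot\|_q$, hence also for \eqref{frame}. The sum for $\mathbf DY_j$ telescopes. It follows that
\[
m\cdot\nabla Y_j=O(a^{20}),\qquad\nabla\Phi_j=O(1),\qquad|\nabla\Phi_j-\Id|\le|\mathbf Dx'|+C/\G.
\]
Put $k_{j,i}=(\nabla\Phi_j)^{-1}k_i$ and $n_{j,i}=\nabla(n_i\cdot\Phi_j)$. We claim that there are slow functions $c_{j,i}=O(1)$ on $\Omega_j$ with $c_{j,i}\ge1/8$ and
\begin{equation}\label{geom}
\sum_ic_{j,i}\Big(k_{j,i}\otimes k_{j,i},\ \ d_ik_{j,i}^\perp,\ \ -\varsigma_i(n_{j,i}\cdot S_*k_{j,i})\,k_{j,i}^\perp\Big)=(S_*+y_1,\ y_2,\ y_3).
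\end{equation}
Write the left side as $\mathcal Lc$, with $\mathcal L:\mathbb R^{24}\to\mathbb R^{10}$. Suppose first that $\nabla\Phi_j=\Id$ and $m$ is parallel to $\e_1$. Then $\mathcal L$ maps $c^0=(\frac14,\dots,\frac14)$ to $(S_*,0,0)$. It is onto, because the signs $d_i,\varsigma_i$ separate the three components, and each component is onto, the third by \eqref{aniso}. For small $\delta_*$ and $a_0$ we may therefore take
\[
c=c^0+\mathcal L^T(\mathcal L\mathcal L^T)^{-1}\big((S_*+y_1,y_2,y_3)-\mathcal Lc^0\big).
\]
The flux that the shear waves will carry is
\[
\Sigma=A^2\,\mathcal C^{-1}\sum_{j,i}g_{j,i}^2c_{j,i}\big(k_{j,i}\otimes k_{j,i},\ d_ik_{j,i}\big)=O(A^2).
\]
It depends only on $(x,\tau_1,\tau_2)$.

\medskip\noindent\textbf{Step 2. The Newton correction.}
For $l=1,2$ and $j\equiv l$ (mod 2), put $\theta_l=\lambda_l\,\e_2\cdot\Phi_j+\nu_lx_1$ on $\Omega_j$. This is well defined modulo $2\pi$, since $\lambda_l$ is an integer and $\Phi_j-x$ is periodic. For $f=O(M)$ of level $l\le2$,
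\begin{equation}\label{Dl}
m\cdot\nabla f=m_1\nu_l\p_{\tau_l}f+O(\nu_lM/\G).
\end{equation}

We now solve the linearized equations approximately. Let a vector $G$ and a scalar $G'$ be of level $l\le2$ and of size $O(\lambda_lM)$. With $n,\Pi$ as in Lemma \ref{inv}, define $\tilde p,w,w'$ of level $l$ by
\[
|\nabla\theta_l|\p_{\tau_l}\tilde p=n\cdot G,\qquad m_1\nu_l\p_{\tau_l}w=\Pi G,\qquad m_1\nu_l\p_{\tau_l}(u\cdot w-c_pTw')=G'.
\]
Then $\tilde p=O(M)$ and $w,w'=O(M_1)$, where $M_1=M\lambda/\nu$. Since $w\cdot\nabla\theta_l=0$, we have $\dv(\rho w+w'm)=O(\lambda_lM_1/\G)$.

Let $\delta V=\mathcal P(\rho w+w'm,\rho w',\tilde p)$. By Lemma \ref{inv}, the corresponding first order variations of $u$ and $B$ are
\[
\dot u=w+O(M_1/\G),\qquad\dot B=u\cdot w-c_pTw'+O(M_1/\G).
\]
Linearizing \eqref{ident} and using \eqref{grad} and \eqref{Dl}, we get
\[
\dv(\p_VF\,\delta V)=\big(m\cdot\nabla\dot u+\nabla\tilde p,\ m\cdot\nabla\dot B\big)+O(\mu M_1)=(G,G')+O(\lambda_lM/\G).
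\]
Start with $(G,G')=-\dv[\Sigma]_l$ and $M=A^2$, repeat $N$ times on the remainder, and add the increments for $l=1,2$. This gives a state $\hat V$ with
\begin{equation}\label{newton}
\hat V-V=O(W),\qquad\nabla\hat V=O(\mu),\qquad\dv[F(\hat V)+\Sigma]_l=O(\lambda_lW^2)\quad(l=1,2).
\end{equation}

The same iteration, applied to \eqref{Dl}, gives $Y_j^*=[Y^*_j]_1+[Y^*_j]_2$ on $\Omega_j$ with
\[
[Y_j^*]_l=O(W/\nu_l),\qquad m\cdot\nabla Y_j^*=-(\hat m-m)\cdot\nabla Y_j+O(a^{20}).
\]
Put $\hat Y_j=Y_j+Y_j^*$ and $\hat\Phi_j=(x_1,\hat Y_j)$. Since $W\lambda/\nu=W^2/A^2$,
\begin{equation}\label{hatY}
\nabla\hat\Phi_j-\nabla\Phi_j=O(W^2/A^2),\qquad\hat m\cdot\nabla\hat Y_j=O(W^3/A^2).
\end{equation}

\medskip\noindent\textbf{Step 3. The shear waves.}
Near $\supp g^\sharp_{j,i}$ put $\varsigma=\varsigma_i$ and
\[
\theta_3=\lambda_3\,n_i\cdot\hat\Phi_j+\varsigma\omega x_1,\qquad\theta_4=\lambda_4\,n_i\cdot\hat\Phi_j.
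\]
For $l=1,2$ and $j\equiv l$ (mod 2), put $\theta_{4+l}=\lambda_{4+l}\,\e_2\cdot\hat\Phi_j$ on $\Omega_j$. Define
\begin{gather*}
(v,d)=A\sum_{j,i}g_{j,i}\Big(\frac{2c_{j,i}}\rho\Big)^{1/2}\big((\nabla\hat\Phi_j)^{-1}k_i,\ d_i\big)\cos\tau_3=O(A),\\
\check V=\hat V+\mathcal P(\hat\rho v+d\hat m,\ \hat\rho d,\ 0).
\end{gather*}
The terms of the sum have disjoint supports. On $\supp g^\sharp_{j,i}$ we have $v\cdot\nabla(n_i\cdot\hat\Phi_j)=0$, because $n_i\cdot k_i=0$. On $K_5\cup K_6$ we have $v=0$. Thus $\dv(\hat\rho v+d\hat m)=O(\lambda_2A)$, and Lemma \ref{inv} gives
\begin{equation}\label{checkm}
\check m-\hat m=\hat\rho v+d\hat m+O(A\lambda_2/\lambda_3).
\end{equation}

Both $\lambda_6W^3/A^2$ and $\lambda_6A\lambda_2/\lambda_3$ are at most $C\G^{13}\mu/r\le\mu$. Hence \eqref{hatY} and \eqref{checkm} yield the following form of $\check D=\check m\cdot\nabla$:
\begin{equation}\label{Dcheck}
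\check D=m\cdot\nabla_x+m_1\big(\nu_1\p_{\tau_1}+\nu_2\p_{\tau_2}+\varsigma\omega\p_{\tau_3}\big)+\mu\mathcal Z.
\end{equation}
Here $\mathcal Z$ is a combination of the fields \eqref{frame} with coefficients $O(1)$. In particular, $\check Df=O(\omega M)$ for every profile $f=O(M)$. Also $\check D\check V=O(\mu)$ and $\nabla\check V=O(\lambda_3A)$. By \eqref{ident},
\begin{equation}\label{n1}
\dv\big(F(\check V)-F(\hat V)\big)=\check D(\check u-\hat u,\check B-\hat B)+(\check m-\hat m)\cdot\nabla(\hat u,\hat B)+O(A)=O(\omega A).
\end{equation}
By \eqref{q1} at $\hat V$, together with \eqref{hatY} and \eqref{checkm},
\begin{equation}\label{n2}
\av{F(\check V)-F(\hat V)}_2=\Sigma+O(W^2).
\end{equation}

\medskip\noindent\textbf{Step 4. The entropy waves.}
Let $h=H^2(1+y_5)+h'+h''$, where
\begin{align*}
h'&=-\frac{A_+^2}{\varsigma\omega m_1T}\,\nabla\theta_3\cdot S_*v=O(\G^{13}A^2),\\
h''&=\frac E{m_1}\Big(\frac{\p_{\tau_1}^{-1}\xi_1}{\nu_1}+\frac{\p_{\tau_2}^{-1}\xi_2}{\nu_2}+\frac{\p_{\tau_3}^{-1}\xi_3}{\varsigma\omega}\Big)=O(H^2/\G).
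\end{align*}
Then $H^2/4\le h\le2H^2$. Define
\begin{equation}\label{varrho}
\varrho=2\Big(\frac h{c_p}\Big)^{1/2}\sum_{l=4}^6\psi_l\cos\tau_l=O(H),\qquad\text{so that}\qquad\frac{c_p}2\av{\varrho^2}_3=h.
\end{equation}
Next put
\[
\epsilon=\frac{c_p\,y_4}{2\G^9m_1(1+y_5)},\qquad
\vartheta'=\frac{\G^7ET}{A_+^2}\sum_{l=4}^6\frac{\p_{\tau_l}^{-1}\xi_l}{S_*u\cdot\nabla\theta_l},\qquad\vartheta=\epsilon\varrho+\vartheta'.
\]
By \eqref{aniso}, $S_*u\cdot\nabla\theta_l\ge\lambda_l/C$ when $\delta_*$ is small. So $\vartheta'=O(A/\G^2)$ and $\vartheta=O(A/\G)$. The new state is
\[
V_+=\check V+\mathcal P\big((\varrho+\vartheta)\check m,\ \varrho\check\rho,\ 0\big).
\]

Since $\dv((\varrho+\vartheta)\check m)=\check D(\varrho+\vartheta)=O(\omega H)$, Lemma \ref{inv} and \eqref{rel} give
\begin{equation}\label{plus}
m_+-\check m=(\varrho+\vartheta)\check m+O(P),\qquad u_+-\check u=\vartheta u+O(H^2),\qquad B_+-\check B=-c_pT\varrho+O(A).
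\end{equation}
As $P\lambda_6\simeq\G^2\omega H$, it follows that $(m_+-\check m)\cdot\nabla f=O(\G^2\omega HM)$ for every profile $f=O(M)$.

Put $\Theta=(u_+-\check u,B_+-\check B)=O(H)$. By \eqref{ident},
\[
\dv\big(F(V_+)-F(\check V)\big)=\check D\Theta+(m_+-\check m)\cdot\nabla(\check u,\check B)+(m_+-\check m)\cdot\nabla\Theta-\kappa(\rho_+\nabla\varphi_+-\check\rho\nabla\check\varphi,0).
\]
The last three terms are $O(\mu H+P\lambda_3A)$, $O(\G^2\omega H^2)$ and $O(H)$ respectively. Since $\av{V_+-\check V}_3=0$, the average $\av\cdot_3$ of the second term vanishes, and those of $\Theta$ and of the last term are $O(H^2)$. Therefore
\begin{equation}\label{r1}
\begin{gathered}
\dv\big(F(V_+)-F(\check V)\big)=\check D\Theta+O(\mu H)=O(\omega H),\\
\dv\av{F(V_+)-F(\check V)}_3=O(\G^2\omega H^2)=O(\lambda W^2).
\end{gathered}
\end{equation}

\medskip\noindent\textbf{Step 5. The new flux.}
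We have $\dv[F(V_+)]_l=O(\lambda_lP)$ for every $l$. For $l=1,2$ this follows from \eqref{newton}, \eqref{n2} and \eqref{r1}. For $l=3$ it follows from \eqref{n1} and \eqref{r1}, and for $l\ge4$ from \eqref{r1}. Define
\[
R^\circ=A_+^2\big(S_*,\ (1+\epsilon)S_*u\big),\qquad R_+=R^\circ-\mathcal RF(V_+).
\]
The flux $R^\circ$ is slow. By Lemma \ref{inv},
\begin{equation}\label{Rplus}
R_+=R^\circ+O(P),\qquad\dv\big(F(V_+)+R_+\big)=\dv\av{F(V_+)+R_+}.
\end{equation}
Let $\mathcal Q=Q(V)+z\cdot R+em+J$. Three defects remain to be removed:
\begin{align*}
\mathsf M&=\av{F(V_+)+R_+}-F(V)-R,\\
\mathsf N&=\av{Q(V_+)+z_+\cdot R_++H_{q+1}^2m_+}-\mathcal Q-z\cdot\mathsf M,
\end{align*}
and the oscillating part $\mathcal E-\av{\mathcal E}$ of $\mathcal E=R_+:\nabla z_+$.

\medskip\noindent\textbf{Step 6. Calculation of the defects.}

\smallskip\noindent\emph{(a) The mean flux.}
Write $\mathcal C\mathsf M=(\mathsf S,\mathsf g)$. We apply \eqref{q1} to $\delta V=V_+-V=O(H)$, which has zero mean. Here
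\[
\dot u=v+\vartheta u+O(W),\qquad\delta\rho=\rho(d+\varrho)+O(W).
\]
A product of $v$ or $d$ with $\varrho$ or $\vartheta$ has zero mean. Since $HW=A^2/r$, $\vartheta^2=O(A^2/\G^2)$ and $R^\circ=O(A_+^2)$, we get
\[
(\mathsf S,\mathsf g)=\big(\rho\av{v\otimes v},\ \rho\av{dv}+\av{\varrho\vartheta}m\big)-\mathcal CR+O(A^2/\G).
\]
Moreover $m_1\av{\varrho\vartheta}=\G^7A^2y_4+O(\G^6A^2)$. Now \eqref{geom} and \eqref{ind} give
\begin{equation}\label{da}
\mathsf S=A^2\big(y_1+O(\G^{-1})\big),\qquad\mathsf g^\perp=A^2\big(y_2+O(\G^{-1})\big),\qquad\mathsf g_1=\G^7A^2\big(y_4+O(\G^{-1})\big).
\end{equation}

\smallskip\noindent\emph{(b) The mean entropy flux.}
We use \eqref{q2} with $\tilde V=V_+$. The terms II, the term $\av{(z_+-z)\cdot R_+}$ and $J$ are all $O(HA^2)$. So
\[
\mathsf N=\av{m_+\mathcal H}+(H_{q+1}^2-e)m+O(HA^2).
\]
By \eqref{plus}, $u_+-u=O(A)$. Hence
\[
\mathcal H=\frac{c_p}2\varrho^2+c_p\varrho\,\frac{\check\rho-\rho}\rho+O(A^2),\qquad\av{\mathcal H}_3=h+O(A^2).
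\]
Also $m_+=m+O(H)$ and $m_+^\perp=\rho v^\perp+O(W)$. Therefore
\[
\mathsf N_1=m_1H^2y_5+O(\G A^2),\qquad\mathsf N^\perp=\rho\av{v^\perp h}+O(\G^8A^3).
\]
Only the level 3 part of $h$ contributes to the last average, and $[h'']_3=O(\G^{12}A^2)$. The contribution of $h'$ is given by the third component of \eqref{geom}. We obtain
\begin{equation}\label{db}
\mathsf N_1=m_1H^2\big(y_5+O(\G^{-1})\big),\qquad\mathsf N^\perp=\frac{\G^{13}A^3}{m_1T}\big(y_3+O(\G^{-1})\big).
\end{equation}

\smallskip\noindent\emph{(c) Levels 4, 5 and 6 of $\mathcal E$.}
We have $\nabla z_+=O(\lambda_6H)$ and $P\lambda_6H\simeq\G^6E$. So $\mathcal E=R^\circ:\nabla z_++O(\G^6E)$. Since $z=\rho(u,-1)/p$, \eqref{plus} gives
\begin{equation}\label{zplus}
z_+-\check z=T^{-1}\big((\varrho+\vartheta)u,\ -\varrho\big)+O(H^2).
\end{equation}
On contracting the gradient of this with $R^\circ$, the terms containing $\nabla\varrho$ cancel:
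\[
R^\circ:\nabla(z_+-\check z)=\frac{A_+^2}T\,S_*u\cdot\nabla\vartheta'+O\big(A_+^2(\lambda_6H^2+\lambda H)\big).
\]
The remainder is $O(\G^6E)$. The term $R^\circ:\nabla\check z$ does not depend on $\tau_4,\tau_5,\tau_6$. By \eqref{grad} and the definition of $\vartheta'$,
\begin{equation}\label{dc}
[\mathcal E]_l=\G^7E\big(\xi_l+O(\G^{-1})\big)\qquad(l=4,5,6).
\end{equation}

\smallskip\noindent\emph{(d) Levels 1, 2 and 3 of $\mathcal E$.}
Put $\tilde z=z_+-\av{z_+}_3$ and $\tilde R=R_+-\av{R_+}_3$. By the product rule and \eqref{Rplus},
\begin{equation}\label{split}
\av{\mathcal E}_3=\av{R_+}_3:\nabla\av{z_+}_3+\dv\av{\tilde z\cdot\tilde R}_3+\big\langle\tilde z\cdot\dv\big(F(V_+)-F(\check V)\big)\big\rangle_3.
\end{equation}

For the first term, \eqref{checkm} and \eqref{zplus} give
\[
\av{z_+}_3=\hat z+T^{-1}(v+du,-d)+O(\G^{-9}A).
\]
We also have $\nabla\hat z=O(\mu)$, $\av{R_+}_3=A_+^2(S_*,S_*u)+O(\G^{-9}A_+^2)$ and $A_+^2\lambda_3A\simeq\G E$. The terms containing $\nabla d$ cancel, and the first term of \eqref{split} equals
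\[
\frac{A_+^2}T\nabla\theta_3\cdot S_*\p_{\tau_3}v+O(E/\G)=-\varsigma\omega m_1\p_{\tau_3}h'+O(E/\G).
\]

The second term is $O(\lambda_3HP)=O(\omega AH)=O(E/\G^4)$.

For the third term, $\tilde z=\varrho z+O(A)$ by \eqref{zplus}. By \eqref{plus} and \eqref{r1},
\[
z\cdot\dv\big(F(V_+)-F(\check V)\big)=c_p\check D\varrho+O(\omega A+\mu H).
\]
The operator $\check D$ commutes with $\av\cdot_3$. So by \eqref{varrho} the third term is
\[
\frac{c_p}2\check D\av{\varrho^2}_3+O(\omega AH+\mu H^2)=\check Dh+O(E/\G^4).
\]
Finally, \eqref{Dcheck} and the identity $\nu_2\G^{13}A^2=E/\G$ give
\[
\check Dh=H^2m\cdot\nabla y_5+\varsigma\omega m_1\p_{\tau_3}h'+E(\xi_1+\xi_2+\xi_3)+O(E/\G).
\]
The first term on the right is slow, and the term with $h'$ cancels the one found above. Thus
\begin{equation}\label{dd}
[\mathcal E]_l=E\big(\xi_l+O(\G^{-1})\big)\qquad(l=1,2,3).
\end{equation}

\medskip\noindent\textbf{Step 7. The choice of $X$.}
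Define
\[
\mathcal T(X)=\Big(\frac{\mathsf S}{A^2},\ \frac{\mathsf g^\perp}{A^2},\ \frac{m_1T\,\mathsf N^\perp}{\G^{13}A^3},\ \frac{\mathsf g_1}{\G^7A^2},\ \frac{\mathsf N_1}{m_1H^2},\ \sum_{l=1}^3\frac{[\mathcal E]_l}E+\sum_{l=4}^6\frac{[\mathcal E]_l}{\G^7E}\Big).
\]
This has the same form as $X$. Note that the sets $K_l$ do not depend on $X$, although $\theta_3,\dots,\theta_6$ do. By \eqref{da}, \eqref{db}, \eqref{dc} and \eqref{dd},
\[
\mathcal K(X):=X-\mathcal T(X)=O(\G^{-1}).
\]

We also need a difference estimate. Let $X,X'$ satisfy our standing assumptions, with $X'-X=O(M)$. Consider
\[
X_t=X+t(X'-X)/M,\qquad0\le t\le M,
\]
and add $\p_t$ to the frame \eqref{frame}. Then $|X_t|\le\delta_*$, and $X_t=O(1)$ for the enlarged frame. The stage $q$ solution and the cutoffs do not depend on $t$. Steps 1--6 used only algebraic identities, Lemma \ref{calc}, and averages and primitives in $\tau$, so they remain valid for the enlarged frame. Hence $\p_t\mathcal K(X_t)=O(\G^{-1})$. Integrating in $t$,
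\[
\mathcal K(X')-\mathcal K(X)=O(M/\G).
\]

Now put $X^0=0$ and $X^{n+1}=\mathcal K(X^n)$ for $n\le N$. The constants grow with $n$, but $N$ is fixed. So for small $a_0$ all iterates are $O(\G^{-1})$ and satisfy $|X^n|\le\delta_*$. By induction, $X^{n+1}-X^n=O(\G^{-n-1})$. We take $X=X^N$. Then $\mathcal T(X)=O(a^{20})$, and since $\G^7E\le1/a$,
\begin{equation}\label{small}
\mathsf M,\ \mathsf N,\ \mathcal E-\av{\mathcal E}=O(a^{19}).
\end{equation}

\medskip\noindent\textbf{Step 8. The stage $q+1$ solution.}
Put
\[
V_{q+1}=V_+,\quad R_{q+1}=R_+-\mathsf M,\quad e_{q+1}=H_{q+1}^2,\quad\mathcal Q_+=Q(V_+)+z_+\cdot R_{q+1}+e_{q+1}m_+.
\]
By \eqref{Rplus}, $\dv(F(V_+)+R_{q+1})=\dv(F(V)+R)=0$. Then \eqref{ident} gives
\[
\dv\mathcal Q_+=R_{q+1}:\nabla z_+=\mathcal E+O(a^{15}).
\]
By \eqref{small} and Lemma \ref{inv}, the vector $J_+=\mathcal Q-\av{\mathcal Q_+}-\mathcal R\mathcal Q_+$ is $O(a^{15})$. It satisfies $\dv(\mathcal Q_++J_+)=\dv\mathcal Q=-\sigma_q$. Put
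\[
J_{q+1}=J_+-\e_1\int_0^{x_1}(\sigma_{q+1}-\sigma_q)(t,x')\,dt.
\]
Now substitute $\tau_l=\theta_l$. Where a phase is undefined, the profiles do not depend on the corresponding variable. We obtain a smooth solution of \eqref{relax} on $\Omega$ with $\sigma_{q+1}$.

It remains to check \eqref{ind}. By \eqref{Dcheck} and \eqref{plus}, the fields $\lambda_6^{-1}\p_k$ and $\omega^{-1}m_+\cdot\nabla$ are combinations of \eqref{frame} with coefficients $O(1)$. Moreover
\[
\Lambda_{q+1}=\G^{46}r^3\lambda\ge\G\lambda_6,\qquad\Lambda_{q+1}a_{q+1}\ge\G\lambda_6H\ge\G\omega.
\]
By Lemma \ref{calc}, a profile $f=O(M)$ therefore becomes a function satisfying
\[
|Z^If|\le CM(C/\G)^{|I|}(|I|!)^2
\]
for the frame of $\|\cdot\|_{q+1}$. By \eqref{sig}, the integral in $J_{q+1}$ satisfies this bound with $M=a^4$. We have
\begin{gather*}
V_+=O(1),\qquad\nabla V_+=O(\lambda_6H),\qquad U=O(H),\\
S_{q+1}-A_+^2S_*=O(P),\qquad f_{q+1}-S_{q+1}u_+=O(\G^{-9}A_+^2).
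\end{gather*}
Since $\G_{q+1}\le\G^2$ and $\G a^4\le A_+^3$, these give \eqref{ind} at stage $q+1$ and \eqref{incr}, provided that $a_0$ is small. Every operation applied to the stage $q$ solution was local in $x$. This proves Proposition \ref{step}.\qed

\subsection{Proof of Theorem \ref{main}}

\noindent\textbf{Step 1. Existence.}
Start with the background $V_0$ and
\[
R_0=a_1^2\big(S_*,\ u_0(\e_2+\e_3)\big),\qquad e_0=H_0^2-\frac{3a_1^2}{p_0},\qquad J_0=0.
\]
Then $\dv R_0=0$, and $z_0\cdot R_0+e_0m_0=H_0^2m_0$ is constant. Since $V_0$ is analytic, this is a stage $0$ solution when $a_0$ is small.

Apply Proposition \ref{step} repeatedly. The condition $|V_q-V_0|\le\delta_*$ persists, because $\sum_qH_q\to0$ as $a_0\to0$. Since $H_q\le a_{q+1}^{1-\eta}$, interpolation in \eqref{incr} gives
\[
\sum_q\big(\|V_{q+1}-V_q\|_{C^\alpha}+\|\varphi_{q+1}-\varphi_q\|_{C^{2,\alpha}}\big)\le C\sum_qa_{q+1}^{1-\eta-\alpha(3+46\eta)}.
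\]
The right side tends to zero with $a_0$. So $V_q$ converges to a subsonic state within distance $\delta$ of the background. Also $R_q,e_q,J_q\to0$ and $\sigma_q\to\sigma$ uniformly. In the limit, \eqref{relax} becomes $\dv F(V)=0$ and $\dv(ms)=\sigma$. This proves (i).

\medskip\noindent\textbf{Step 2. Nonuniqueness.}
Take a Gevrey function $\beta$, compactly supported in $\mathcal B$ and equal to one on a smaller ball $\mathcal B'$. For all large $q$ we have $\beta=O(1)$ with a constant independent of $\mathcal B$. At each such stage we may replace $\cos\tau_l$ in \eqref{varrho} by $\cos(\tau_l+\pi\beta)$, and all the estimates remain valid. Every sequence of these binary choices gives a solution as in (i). By locality, all these solutions agree outside $\mathcal B$.

Suppose that two sequences first differ at stage $q$. In $\mathcal B'$ the two constructions at that stage are related by the translation $\tau_l\mapsto\tau_l+\pi$, $l=4,5,6$. So they have the same phases and opposite $\varrho$ there, and the two densities differ by $2\check\rho\varrho+O(a^{20})$.

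By \eqref{grad}, for $l\ge4$ the part $[\varrho^2]_l$ is the divergence of a field of size $O(H^2/\lambda_l)$, plus $O(H^2/\G)$. Substitute the phases and integrate $\varrho^2$ against a fixed nonnegative test function in $\mathcal B'$. By \eqref{varrho}, we get $\sup_{\mathcal B'}|\varrho|\ge H_q/C$ for large $q$. Later stages change the densities by at most $CH_{q+1}$, which is much smaller. Hence distinct sequences give distinct solutions. This proves (ii).\qed

\begin{remark}
The subsonic condition was not used in Proposition \ref{step}. The same proof gives supersonic flows with prescribed entropy production near any one dimensional supersonic flow.
\end{remark}

\begin{remark}
The boundary data of our solutions are produced by the construction, and are only known to be H\"older continuous. So there is no conflict with uniqueness for smooth data. The proof uses the entropy as an independent unknown, and it does not give the corresponding local energy inequality for the isentropic system. We do not treat the endpoint $\alpha=1/3$ or nozzles with solid walls.
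\end{remark}

\section{Appendix}

\noindent\textbf{Proof of Lemma \ref{quad}.}
Let $w=\tilde u-u$. Then
\[
\tilde\rho w=\rho\dot u,\qquad w=\dot u-\frac{\delta\rho}\rho\dot u+\mathrm{III},\qquad\tilde m\otimes w=\tilde\rho\,w\otimes w+\rho\,u\otimes\dot u.
\]
With $S=\rho\dot u\otimes\dot u$, it follows that
\begin{align*}
\tilde m\otimes\tilde u-m\otimes u&=S+\mathrm I+\mathrm{III},\\
\tfrac12\tilde m|\tilde u|^2-\tfrac12m|u|^2&=Su+\tfrac12(\operatorname{tr}S)u+\mathrm I+\mathrm{III},\\
c_p(\tilde m\tilde T-mT)=c_p(\tilde p\tilde u-pu)&=-c_pT\,\delta\rho\,\dot u+\mathrm I+\mathrm{II}+\mathrm{III}.
\end{align*}
The changes in the electric terms are of the form $\mathrm I+\mathrm{II}$. This proves \eqref{q1}.

Apart from the electric terms,
\[
Q(\tilde V)-z\cdot F(\tilde V)=\frac{\tilde m}T\Big(\frac12|w|^2-\frac12|u|^2+c_p\tilde T-T\tilde s\Big)-\frac{\tilde p\,u}T.
\]
Since $\tilde s=s+c_p\ln(\tilde T/T)-\ln(\tilde p/p)$, the right side is $\tilde m\mathcal H+\tilde m\ln(\tilde p/p)$ plus an affine function of $\tilde V$. The term $\tilde m\ln(\tilde p/p)$ is of the form $\mathrm I+\mathrm{II}$. This proves \eqref{q2}.\qed

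\medskip\noindent\textbf{Proof of Lemma \ref{calc}.}
At a fixed point, let
\[
|f|_t=\sum_{n\ge0}\frac{t^n}{(n!)^2}\max_{|I|=n}|Z^If|.
\]
Then $f=O(M)$ if and only if $|f|_t\le CM$ for some $t,C>0$. Leibniz' rule and $\binom nj\le\binom nj^2$ give $|fg|_t\le|f|_t|g|_t$. For $t/2\le t'<t$,
\[
|Z_if|_{t'}\le t^{-1}\sup_n\,(n+1)^2(t'/t)^n\,|f|_t\le\frac{Ct}{(t-t')^2}|f|_t.
\]
This proves (i). For (ii), apply a product of $n$ of the new fields, and decrease the parameter by $t/(2n)$ for each factor. The result is bounded by $(Cn^2)^n|f|_t$, and $n^{2n}\le C^n(n!)^2$. For (iii), apply (ii) to $G$ and the fields $Z_i+(Z_if)\cdot\nabla_y$.\qed

\medskip\noindent\textbf{Proof of Proposition \ref{rigid}.}
Arbitrary smooth fields with $\rho,p>0$ satisfy
\[
T\dv(ms)=\dv(mB)-u\cdot\big(\dv(m\otimes u)+\nabla p-\kappa\rho\nabla\varphi\big)+(Ts-B+|u|^2)\dv m.
\]
Divide by $T$ and apply this to the mollifications of $\rho,u,p,\varphi$ at scale $\ell$. By Taylor's formula, mollification commutes with smooth functions of these fields up to an error bounded by $C\ell^{2\alpha}$. So each of the three residuals of \eqref{EP} on the right is the divergence of a field bounded by $C\ell^{2\alpha}$, plus a term that tends to zero locally uniformly. Their multipliers are bounded and have gradients bounded by $C\ell^{\alpha-1}$. Against a test function, the right side is therefore at most $C\ell^{3\alpha-1}+o(1)$. Letting $\ell\to0$ gives $\dv(ms)=0$.\qed

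\end{document}
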